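\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{probl}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\Inf}{\mathrm{Inf}}

\begin{document}

\begin{center}
{\Large\bf Pseudorandom generators for polynomial threshold functions: polylogarithmic seeds in every degree}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract}: Let $U$ be a vector of $n$ independent random signs, or of $n$ independent standard Gaussian variables, and fix $d\geq1$ and $\gamma>0$. From $O(\log(n/\eps)\log^{1+\gamma}(1/\eps))$ random bits we construct explicitly a vector $X$ such that $p(X)$ and $p(U)$ are within Kolmogorov distance $\eps$ for every polynomial $p$ of degree at most $d$. Thus polynomial threshold functions of any fixed degree admit pseudorandom generators with polylogarithmic seed length and polynomially small error. For $\eps=1/n$, the seed length drops from $\exp(O(\sqrt{\log n}))$ to $O(\log^{2+\gamma}n)$. We also obtain seed length $O(d^2\log n)+C_{d,\eps}$. The proofs combine a recursive construction with a discrete analogue of the fourth moment phenomenon, in which integrals of products of kernels are controlled by contractions.}

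\section{Introduction and main results}

Let $U$ be either uniform on $\{-1,1\}^n$ (the {\it Boolean case}) or a standard Gaussian vector in $\R^n$ (the {\it Gaussian case}). A {\it polynomial threshold function} (PTF) of degree $d$ is a function $\one_{\{p\geq0\}}$, where $p$ is a real polynomial of degree at most $d$. We ask how many random bits are needed to imitate $U$ as far as all such functions are concerned.

Throughout, $n\geq2$, $0<\eps\leq1/2$, and logarithms are in base $2$. The letter $C$ denotes constants that depend only on their subscripts and may change from line to line.

\begin{defi}
A random vector $X$ {\it $\eps$-fools} a class of functions if $|E[F(X)]-E[F(U)]|\leq\eps$ for every $F$ in the class. A {\it generator} with {\it seed length} $s$ is a map $G$ defined on $\{0,1\}^s$; it $\eps$-fools the class if its value at a uniform point does. It is {\it explicit} if it can be evaluated deterministically in time polynomial in $n$, $1/\eps$ and $s$, the parameters $d$ and $\gamma$ below being fixed.
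\end{defi}

Fooling PTFs of degree $d$ amounts to requiring $d_{Kol}(p(X),p(U))\leq\eps$ for all $p$ of degree at most $d$. A counting argument shows that seed length $O(d\log n+\log(1/\eps))$ is possible, but yields no explicit generator. The basic explicit result is the following.

\begin{thm}[Meka and Zuckerman -- see \cite{MZ}]
In the Boolean case, PTFs of degree $d$ are $\eps$-fooled by an explicit generator with seed length $C_d\,\eps^{-O(d)}\log n$. For $d=1$, seed length $O(\log n+\log^2(1/\eps))$ suffices.
\end{thm}

\begin{rem}
The dependence on $\eps$ has been improved several times.
\begin{enumerate}
\item In the Boolean case, Kane \cite{K17} obtained $C_d\,\eps^{-12}\log n$. For $d=2$, Kane and Rao \cite{KR} obtained $\eps^{-o(1)}\log n$. For $d=1$, the generator of Gopalan, Kane and Meka \cite{GKM} is optimal up to powers of $\log\log(n/\eps)$.
\item In the Gaussian case, one can achieve $(d/\eps)^{O(1)}\log n$ (see \cite{OST,KM}), or $C_{d,c}\,\eps^{-c}\log n$ for any $c>0$ (see \cite{K14}). For $d=2$, Kane \cite{K15} reached a power of $\log(n/\eps)$.
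\item The method of Nisan and Wigderson \cite{NW}, as developed in \cite{LVW,V,ST}, gives seed length $2^{O(\sqrt{d\log n})}\log^{O(1)}(1/\eps)$.
\end{enumerate}
For $\eps=1/n$, none of these bounds is better than $\exp(O(\sqrt{\log n}))$ when $d\geq2$ in the Boolean case, or when $d\geq3$ in the Gaussian case.
\end{rem}

The following question lies behind \cite{K14,K15,KR}. To our knowledge it has remained open, even for $d=2$ in the Boolean case.

\begin{probl}\label{pb}
Fix $d\geq2$. Are PTFs of degree $d$ $\eps$-fooled by an explicit generator whose seed length is bounded by a power of $\log(n/\eps)$?
\end{probl}

Our main result answers Problem \ref{pb} positively, with a power that does not depend on $d$.

\begin{thm}[Polylogarithmic seeds]\label{t:A}
Fix $d\geq1$ and $\gamma>0$. In both the Boolean and the Gaussian case, PTFs of degree $d$ are $\eps$-fooled by an explicit generator with seed length at most
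\[
C_{d,\gamma}\,\log(n/\eps)\,\log^{1+\gamma}(1/\eps).
\]
\end{thm}

The second result removes $\eps$ from the coefficient of $\log n$.

\begin{thm}[Additive seeds]\label{t:B}
In both cases, PTFs of degree $d$ are $\eps$-fooled by an explicit generator with seed length at most $Cd^2\log n+C_{d,\eps}$.
\end{thm}

Both theorems come from the study of another class of test functions. It contains $e^{i\xi p}$ for every $\xi\in\R$ and every $p$ of degree at most $d$. We write $[n]=\{1,\dots,n\}$ and $x_S=(x_i)_{i\in S}$.

\begin{defi}
Let $\Sigma_1,\dots,\Sigma_n$ be finite sets. A {\it product of order $d$} is a function on $\Sigma_1\times\dots\times\Sigma_n$ of the form
\[
F(x)=\prod_{S\subseteq[n],\ |S|\leq d}F_S(x_S),
\]
where the kernels $F_S$ are complex-valued and $|F_S|\leq1$. For such functions, fooling refers to a uniform point $U$ of $\Sigma_1\times\dots\times\Sigma_n$.
\end{defi}

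\begin{thm}[Products]\label{t:C}
Fix $d\geq1$ and $\gamma>0$. For every $\ell\geq1$, products of order $d$ on $(\{0,1\}^\ell)^n$ are $\eps$-fooled by an explicit generator with seed length at most
\[
C_{d,\gamma}\,(\log n)^{1+\gamma}\big(\ell+\log(n/\eps)\big).
\]
\end{thm}

Part of our proof resembles an argument of Bierm\'e, Bonami, Nourdin and Peccati \cite{BBNP}. To find optimal rates of normal approximation on a Wiener chaos, they use an iterated expansion whose remainder consists of integrals of products of kernels. A generalized Cauchy-Schwarz inequality bounds each integral by norms of contractions, whatever the pattern of shared variables, and these norms are read off the fourth moment.

We use three analogous steps to prove Theorem \ref{t:sample}. It states that a $2d$-wise independent function, evaluated at hidden random points, fools products of order $d$, and that the number of bits spent on the points does not depend on the size of the values. This fact yields Theorem \ref{t:B}. It also provides the building block of the recursion behind Theorem \ref{t:C}, and it is the reason why the exponents above do not depend on $d$.

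\begin{rem}
\begin{enumerate}
\item In the generalized Cauchy-Schwarz inequality of \cite[Lemma 4.1]{BBNP} each variable occurs in exactly two kernels. The version of the inequality needed here is due to Babai, Nisan and Szegedy \cite{BNS}.
\item One step of our recursion is a Nisan-Wigderson generator, used as in \cite{LVW,V}. The step can be repeated because, as a function of any {\it one} block of its seed, a product of order $d$ is again a product of order $d$. The resulting tree resembles the synthesizer construction of Naor and Reingold \cite{NR}. Iterated designs also appear in \cite{KST}.
\item Products of order $1$ are the Fourier shapes of \cite{GKM}, where they are used to fool PTFs of degree one.
\item The constants $C_{d,\gamma}$ and $C_{d,\eps}$ are very large. Remark \ref{r:uniform} gives a bound with explicit dependence on $d$. We do not reach the non-explicit bound $O(d\log n+\log(1/\eps))$.
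\end{enumerate}
\end{rem}

\subsection{Plan}

Section \ref{s:prelim} gathers the known facts that we use. Section \ref{s:contr} introduces contractions and proves Theorem \ref{t:sample}. Section \ref{s:tech} analyzes the steps of the construction. The main theorems are proved in Section \ref{s:proofs}, and Section \ref{s:appl} treats systems of inequalities and congruences.

\section{Elements of discrete and Gaussian analysis}\label{s:prelim}

\subsection{Products and limited independence}

We shall often use the following {\it substitution rule}, which is clear from the definition. If each variable of a product of order $d$ is replaced by a function of at most $k$ new variables (possibly a constant), the result is a product of order $dk$ in the new variables.

For $d\geq1$ and any function $F$ on $\Sigma_1\times\dots\times\Sigma_n$, let $\|F\|_{(d)}$ be the infimum of $\sum_j|c_j|$ over all representations $F=\sum_jc_jF_j$ by products $F_j$ of order $d$. This is finite, since indicators of points are products of order $1$. It is a submultiplicative norm, and it does not increase under substitutions with $k=1$. If $X$ $\delta$-fools products of order $d$, then
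\begin{equation}\label{e:norm}
|E[F(X)]-E[F(U)]|\leq\delta\,\|F\|_{(d)}.
\end{equation}

A family of random elements of a finite set is called {\it $k$-wise independent} if any $k$ or fewer of them are independent and uniform. Evaluating a uniform polynomial of degree less than $k$ over a field of characteristic $2$, and truncating the values, gives such a family of $M$ elements of $\{0,1\}^\ell$ from
\begin{equation}\label{e:kwise}
k\max(\ell,\lceil\log M\rceil)
\end{equation}
random bits. The field $\F_{2^\ell}$ can be constructed deterministically in time polynomial in $\ell$ (see \cite{Sh}), and we identify it linearly with $\{0,1\}^\ell$.

\subsection{Polynomials}

In this subsection $U$ is uniform on $\{-1,1\}^n$ and $\mathcal N$ is standard Gaussian in $\R^n$. For a multilinear polynomial $p$ of degree at most $d$, set $\|p\|^2=E[p(U)^2]=E[p(\mathcal N)^2]$ and $\Inf_i(p)=\|\partial_ip\|^2$. Then $\sum_i\Inf_i(p)\leq d\|p\|^2$. We need three classical inequalities, valid for $\psi\in C^4(\R)$ and $\lambda>0$:
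\begin{gather}
E[p(U)^4]\leq9^d\|p\|^4,\label{e:bonami}\\
|E[\psi(p(U))]-E[\psi(p(\mathcal N))]|\leq9^d\|\psi^{(4)}\|_\infty\sum_i\Inf_i(p)^2,\label{e:inv}\\
P\big[|p(\mathcal N)|\leq\lambda\big]\leq Cd\,\lambda^{1/d}\quad\text{if }\|p\|=1.\label{e:cw}
\end{gather}
They are Bonami's inequality \cite[Chapter 9]{OD}, the invariance principle (\cite{MOO}, see also \cite[Chapter 11]{OD}), and the Carbery-Wright inequality \cite{CW}.

We also use the theorem of Muroga, Toda and Takasu \cite{MTT}: every PTF of degree one on $\{-1,1\}^m$ can be represented with integer coefficients of absolute value at most $(m+1)^{Cm}$.

\section{Contractions and expansions}\label{s:contr}

\subsection{An inequality for kernels}

\begin{defi}
Let $k\geq1$ and $h:\Sigma_1\times\dots\times\Sigma_k\to\R$. Let $x^0,x^1$ be independent uniform points, and put $x^\omega=(x_1^{\omega_1},\dots,x_k^{\omega_k})$ for $\omega\in\{0,1\}^k$. The {\it total contraction} of $h$ is
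\[
\Con(h)=E\Big[\prod_{\omega\in\{0,1\}^k}h(x^\omega)\Big].
\]
\end{defi}

This is the $2^k$th power of the box norm of $h$. If $k=2$ and $h$ is symmetric, then $\Con(h)=\|h\otimes_1h\|^2$, which is $1/48$ times the fourth cumulant of the double Wiener-It\^o integral of $h$.

\begin{lem}[Generalized Cauchy-Schwarz inequality -- see \cite{BNS}]\label{l:cs}
Let $g_1,\dots,g_k$ be complex functions bounded by $1$, such that $g_i$ does not depend on the $i$th variable. Then
\[
|E[h\,g_1\cdots g_k]|^{2^k}\leq\Con(h).
\]
In particular, $\Con(h)\geq0$.
\end{lem}

\begin{proof}
If $k=1$, then $g_1$ is constant and $\Con(h)=E[h]^2$. Let $k\geq2$. For $a,a'\in\Sigma_k$, set $h_{a,a'}=h(\cdot,a)h(\cdot,a')$. The Cauchy-Schwarz inequality in the first $k-1$ variables removes $g_k$ and gives
\[
|E[h\,g_1\cdots g_k]|^2\leq E_{a,a'}E\Big[h_{a,a'}\prod_{i<k}g_i(\cdot,a)\overline{g_i(\cdot,a')}\Big].
\]
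By induction, the right-hand side is at most $E_{a,a'}[\Con(h_{a,a'})^{2^{1-k}}]$. Since $E_{a,a'}[\Con(h_{a,a'})]=\Con(h)$, Jensen's inequality finishes the proof.
\end{proof}

\subsection{Expanding a kernel}

The next lemma writes a kernel as a term of lower order plus two small remainders. It belongs to the family of weak regularity lemmas \cite{FK,Go}, and the variational proof is close to arguments of Host and Kra \cite{HK}. All its bounds are polynomial in $B$, which is essential below.

\begin{lem}\label{l:exp}
Let $f:\Sigma_1\times\dots\times\Sigma_k\to[-1,1]$ and $B\geq1$. Then
\[
f=B^{2^{k+1}}\,\Gamma+h+g,
\]
where $\Gamma$ is an average of products of order $k-1$, and $h,g$ are real functions with
\[
|h|\leq B,\qquad\Con(h)\leq B^{-2^k},\qquad E|g|\leq1/B.
\]
\end{lem}

\begin{proof}
Let $h$ minimize
\[
\mathcal E(h)=\tfrac12E[(f-h)^2]+2^{-k}B^{2^k}\Con(h)
\]
over the compact set of real functions with $|h|\leq B$. Define
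\[
h^*(x^0)=E_{x^1}\Big[\prod_{\omega\neq0}h(x^\omega)\Big],\qquad\Gamma=B^{-2^k}h^*,\qquad g=f-h-B^{2^k}h^*.
\]
For fixed $x^1$, each of the $2^k-1$ factors in $h^*$ is bounded by $B$ and omits a coordinate of $x^0$. Hence $\Gamma$ has the stated form.

By symmetry, the derivative of $\Con$ at $h$ in a direction $v$ is $2^kE[h^*v]$, so that of $\mathcal E$ is $-E[gv]$. By minimality, $g=0$ where $|h|<B$, and $gh\geq0$ where $|h|=B$. Thus $gh=B|g|$ everywhere. Since $E[h^*h]=\Con(h)$, we get
\[
B\,E|g|+B^{2^k}\Con(h)=E[fh-h^2]\leq\tfrac14 .
\]
Both terms on the left are nonnegative, and the bounds follow.
\end{proof}

\subsection{A fourth moment phenomenon for products}

A product of order $d$ may depend on all of its variables, but the total contraction of one of its kernels involves at most $2d$ points. For $d=2$, the following statement therefore needs only four-wise independence.

\begin{thm}\label{t:sample}
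For all $m,d\geq1$ there is a constant $A=A(m,d)\geq1$ with the following property. Let $0<\delta\leq1/2$, let $\Sigma$ be any finite set, and let $Z_1,\dots,Z_m$ be disjoint sets of cardinality $Q\geq\delta^{-A}$. Let $(R(z):z\in\bigcup_iZ_i)$ be a $2d$-wise independent family of elements of $\Sigma$. Let $z_i$ be uniform in $Z_i$, with $R,z_1,\dots,z_m$ independent. Then $X=(R(z_1),\dots,R(z_m))$ $\delta$-fools products of order $d$ on $\Sigma^m$.
\end{thm}

\begin{proof}
Write $\Lambda(F)=E[F(X)]-E[F(U)]$. List the nonempty subsets of $[m]$ with at most $d$ elements as $S_1,\dots,S_M$, in order of nondecreasing size. Let $e_j$ be the supremum of $|\Lambda(F)|$ over products whose kernels are indexed by $\emptyset,S_1,\dots,S_j$ only. Clearly $e_0=0$. We claim that
\begin{equation}\label{e:rec}
e_j\leq2B^{2^{d+1}}e_{j-1}+10/B\qquad\text{whenever }B\geq1\text{ and }Q\geq dB^{2^{d+1}}.
\end{equation}

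Put $S=S_j$ and $k=|S|$. Consider $F=F_SF'$, where $F'$ uses only the earlier sets. Let $f$ be the real or the imaginary part of $F_S$, and expand it by Lemma \ref{l:exp}. We treat the three terms in turn.

All proper subsets of $S$ come before $S$, so $|\Lambda(\Gamma F')|\leq e_{j-1}$.

The sets $Z_i$ are disjoint and $k\leq d$, so $X_S$ is uniform. Hence $|\Lambda(gF')|\leq2E|g|\leq2/B$.

No earlier set contains $S$, so every kernel of $F'$ omits a variable in $S$. Fixing the variables outside $S$ and applying Lemma \ref{l:cs}, we obtain $|E[(hF')(U)]|\leq1/B$. For $X$, condition on $R$ and argue in the same way with the independent variables $z_i$. Writing $h_R(z_S)=h((R(z_i))_{i\in S})$, this gives
\[
|E[(hF')(X)]|\leq E\big[\Con(h_R)^{2^{-k}}\big]\leq\big(E[\Con(h_R)]\big)^{2^{-k}}.
\]
The quantity $\Con(h_R)$ is an average over $2k$ points $z_i^0,z_i^1$, $i\in S$. They are distinct except with probability at most $k/Q$. When they are distinct, their images under $R$ are independent and uniform. Therefore
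\[
E[\Con(h_R)]\leq\Con(h)+kB^{2^k}/Q\leq2B^{-2^k},
\]
and $|E[(hF')(X)]|\leq2/B$. Altogether $|\Lambda(fF')|\leq B^{2^{d+1}}e_{j-1}+5/B$, which proves (\ref{e:rec}).

Now set $\delta_M=\delta$ and, going downwards, $B_j=12/\delta_j$ and $\delta_{j-1}=B_j^{-2^{d+1}-1}$. If $Q\geq d/\delta_0$, then (\ref{e:rec}) with $B=B_j$ gives $e_j\leq\delta_j$ for all $j$, by induction. Since $\delta_j\leq1/2$, we have $B_j\leq\delta_j^{-5}$. Hence $d/\delta_0\leq\delta^{-A}$ for some $A$ depending only on $M$ and $d$.
\end{proof}

\section{Some technical estimates}\label{s:tech}

\subsection{Producing one more symbol}

\begin{defi}
A map $\phi:(\Sigma')^t\to\Sigma$ is a {\it $(D,\delta)$-extender} if, for $w$ uniform in $(\Sigma')^t$, the vector $(w_1,\dots,w_t,\phi(w))$ $\delta$-fools products of order $D$ in $t+1$ variables.
\end{defi}

In the next statement, the length of an input exceeds that of the output by an amount that does not depend on $\ell$.

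\begin{prop}\label{p:ext}
Let $D\geq1$, $t=2D$ and $0<\delta\leq1/2$. There is an integer $b\leq C_D\log(1/\delta)$ such that, for every $\ell\geq b$, there is a $(D,\delta)$-extender
\[
\phi:(\{0,1\}^{\ell+b})^t\to\{0,1\}^\ell
\]
computable in time polynomial in $\ell$.
\end{prop}

\begin{proof}
Set
\[
\kappa=\lceil A(t+1,D)\log(2/\delta)\rceil,\quad\mu=(t+1)\kappa,\quad b=\big\lceil\log t+2^t(\mu+\log(2/\delta))\big\rceil .
\]
Since $\ell\geq\mu$, we can take disjoint sets $Z_0,\dots,Z_t\subseteq\F_{2^\ell}$, each made of $2^\kappa$ consecutive binary strings. Identify $Z=Z_0\times\dots\times Z_t$ with $\F_2^\mu$, and let $\pi:\F_{2^b}\to\F_2^\mu$ be the projection on the first $\mu$ coordinates.

For $u\in\F_{2^\ell}^t$ and $z\in Z$, let $R_{u,z}$ be the polynomial of degree less than $t$ with $R_{u,z}(z_j)=u_j$ for $1\leq j\leq t$. Write $w_j=(u_j,v_j)\in\F_{2^\ell}\times\F_{2^b}$, and define
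\[
\phi(w)=R_{u,z}(z_0),\qquad\text{where }z=\pi(v_1v_2\cdots v_t).
\]
Let $F$ be a product of order $D$ in $t+1$ variables.

\smallskip\noindent{\it Step 1: $z$ may be replaced by an independent uniform point.}
Fix $u$. For each $z\in Z$, the function $F_z(v)=F(w,R_{u,z}(z_0))$ is a product of order $D<t$ in $v_1,\dots,v_t$. For $\xi\in\F_2^\mu$, put $\chi_\xi(y)=(-1)^{\xi\cdot\pi(y)}$ and $h_\xi(v)=\chi_\xi(v_1\cdots v_t)$. By Fourier inversion on $\F_2^\mu$,
\begin{equation}\label{e:four}
E_v[F(w,\phi(w))]-2^{-\mu}\sum_zE_v[F_z]=2^{-\mu}\sum_z\sum_{\xi\neq0}(-1)^{\xi\cdot z}E_v[h_\xi F_z].
\end{equation}
If $\xi\neq0$, then $\chi_\xi$ is a nontrivial additive character of $\F_{2^b}$. As in \cite{FG}, it follows that
\[
\Con(h_\xi)=E\Big[\chi_\xi\Big(\prod_{j=1}^t(v_j^0+v_j^1)\Big)\Big]=P\Big[\prod_{j<t}(v_j^0+v_j^1)=0\Big]\leq t2^{-b}.
\]
By Lemma \ref{l:cs}, the modulus of (\ref{e:four}) is at most $2^\mu(t2^{-b})^{2^{-t}}\leq\delta/2$.

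\smallskip\noindent{\it Step 2: the case of an independent point.}
Now fix $v$, and let $u$ and $z$ be independent and uniform. For each $z$, interpolation is a bijection. Hence $R=R_{u,z}$ is a uniform polynomial of degree less than $2D$, independent of $z$. Its values are $2D$-wise independent, and
\[
(u_1,\dots,u_t,R_{u,z}(z_0))=(R(z_1),\dots,R(z_t),R(z_0)).
\]
By Theorem \ref{t:sample}, replacing the last entry by an independent uniform symbol changes the expectation of $F$ by at most $\delta/2$.
\end{proof}

\subsection{From $N$ symbols to $N^r$ symbols}

Let $r\geq2$, and let $\phi:(\Sigma')^t\to\Sigma$ be a $(d(r-1),\delta)$-extender. Let $N\geq t$ be a power of $2$, and fix distinct points $\alpha_1,\dots,\alpha_t\in\F_N$. A {\it table} is a map $\F_N\to\Sigma'$, viewed as a vector of $N$ symbols. Given tables $T_1,\dots,T_t$, define a vector $\Phi(T)$ of $N^r$ symbols, indexed by the polynomials $a$ over $\F_N$ of degree less than $r$, by
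\[
\Phi(T)_a=\phi\big(T_1(a(\alpha_1)),\dots,T_t(a(\alpha_t))\big).
\]

\begin{prop}\label{p:step}
Suppose that $T_1,\dots,T_t$ are independent and that each of them $\eta$-fools products of order $d$. Then $\Phi(T)$ $(t\eta+N^r\delta)$-fools products of order $d$.
\end{prop}

\begin{proof}
Let $F$ be a product of order $d$. If all tables but $T_j$ are fixed, each coordinate of $\Phi(T)$ is a function of a single entry of $T_j$. By the substitution rule, $F(\Phi(T))$ is then a product of order $d$ in the entries of $T_j$. We may therefore replace the tables by uniform ones, one at a time, at a total cost of $t\eta$.

Assume now that the tables are uniform, and order the $N^r$ indices. Let $V^i$ agree with $\Phi(T)$ in the first $i$ coordinates and have independent uniform symbols in the others. It suffices to show that $|E[F(V^i)]-E[F(V^{i-1})]|\leq\delta$.

Let $a$ be the $i$th index, and put $w_j=T_j(a(\alpha_j))$. Condition on all other entries of the tables and on the coordinates after the $i$th. A polynomial $a'\neq a$ agrees with $a$ in at most $r-1$ points, so each earlier coordinate is a function of at most $r-1$ of the $w_j$. Thus $F$ becomes a product of order $d(r-1)$ in the variables $w_1,\dots,w_t$ and the $i$th coordinate. That coordinate equals $\phi(w)$ in $V^i$, and is uniform and independent of $w$ in $V^{i-1}$. The bound follows from the definition of an extender.
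\end{proof}

\subsection{Estimates for threshold functions}\label{ss:thr}

Here $U$ is uniform on $\{-1,1\}^n$. After adding a small constant to $p$, every PTF on the cube can be written as $\one_{\{p>0\}}$ with $p$ multilinear and nowhere zero on the cube. Its complement is then the PTF $\one_{\{-p>0\}}$.

\begin{lem}\label{l:weights}
Every PTF $f$ of degree $d$ on $\{-1,1\}^n$ satisfies $\|f\|_{(d)}\leq n^{C_d}$.
\end{lem}

\begin{proof}
Treat the at most $(n+1)^d$ monomials as separate variables and apply \cite{MTT}. We get $f=\one_{\{p\geq0\}}$, where $p$ has integer coefficients and $|p|\leq W$ on the cube, for an integer $W\geq1$ with $\log W\leq n^{C_d}$. Let $M=2W+1$. On $\mathbb Z/M\mathbb Z$, the Fourier coefficients of the indicator of $\{0,\dots,W\}$ satisfy $|c_0|\leq1$ and $|c_j|\leq1/(2|j|)$ for $1\leq|j|\leq W$. Since $f=\sum_{|j|\leq W}c_je^{2\pi ijp/M}$ and each exponential is a product of order $d$, the result follows.
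\end{proof}

Theorem \ref{t:C} and Lemma \ref{l:weights} are enough to solve Problem \ref{pb}. To obtain a seed that is linear in $\log n$, we first reduce the number of symbols to a power of $1/\eps$. We follow the hashing argument of \cite{MZ}, but use only $(4d+1)$-wise independence within each bucket.

Call $p$ {\it $\tau$-regular} if $\max_i\Inf_i(p)\leq\tau\|p\|^2$. A leaf $\rho$ of a decision tree is a subcube, obtained by fixing the coordinates in a set $J_\rho$. We write $p_\rho$ for the restriction of $p$ to it. The next lemma is a simple form of the regularity lemma of \cite{DSTW}.

\begin{lem}\label{l:tree}
Let $p$ be multilinear of degree at most $d$, and let $0<\tau\leq1/2$. There is a decision tree of depth at most $C_d\tau^{-3}$ such that, with probability at least $1-\tau$, the leaf $\rho$ containing $U$ has $p_\rho$ $\tau$-regular.
\end{lem}

\begin{proof}
We may assume $\|p\|=1$. Let $\beta=\tau^2/(32d\cdot81^d)$ and $J=\{i:\Inf_i(p)>\beta\}$, so that $|J|\leq d/\beta$. Let $\rho$ fix the coordinates in $J$ at random. By Jensen's inequality and (\ref{e:bonami}),
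\[
E\|p_\rho\|^2=1,\qquad E\|p_\rho\|^4\leq9^d,\qquad\sum_{i\notin J}E[\Inf_i(p_\rho)^2]\leq9^d\sum_{i\notin J}\Inf_i(p)^2\leq9^dd\beta .
\]
The Paley-Zygmund inequality gives $\|p_\rho\|^2\geq1/2$ with probability at least $9^{-d}/4$. Markov's inequality gives $\max_i\Inf_i(p_\rho)>\tau/2$ with probability at most $9^{-d}/8$. So $p_\rho$ is $\tau$-regular with probability at least $9^{-d}/8$. Repeat the procedure at the leaves that are not $\tau$-regular, for $\lceil8\cdot9^d\ln(1/\tau)\rceil$ rounds in all.
\end{proof}

Let $L\geq2$ be a power of $2$, and let $H:[n]\to[L]$ have $2$-wise independent values. Set $\ell=(4d+1)\lceil\log n\rceil$, and let $Y:\{0,1\}^\ell\to\{-1,1\}^n$ send a uniform point to a $(4d+1)$-wise independent vector. For $\sigma=(\sigma_1,\dots,\sigma_L)\in(\{0,1\}^\ell)^L$, define
\begin{equation}\label{e:X}
X(H,\sigma)_i=Y(\sigma_{H(i)})_i,\qquad i\in[n].
\end{equation}
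For fixed $H$, each coordinate depends on a single $\sigma_j$. Hence, for every function $F$ on the cube,
\begin{equation}\label{e:pull}
\|F(X(H,\cdot))\|_{(d)}\leq\|F\|_{(d)}.
\end{equation}

\begin{prop}\label{p:hash}
There is $L\leq\eps^{-C_d}$, depending only on $d$ and $\eps$, with the following property. For every PTF $f$ of degree $d$ there is a real function $\Psi\leq f$ such that $\|\Psi\|_{(d)}\leq C_{d,\eps}$ and, for $\sigma$ uniform and independent of $H$,
\[
E[\Psi(X(H,\sigma))]\geq E[f(U)]-C_d\,\eps .
\]
In particular, $X(H,\sigma)$ $(C_d\,\eps)$-fools PTFs of degree $d$.
\end{prop}

\begin{proof}
Write $f=\one_{\{p>0\}}$ with $p$ nowhere zero on the cube. Put $\lambda=\eps^d$ and $\tau=\eps\lambda^4$. Take the tree of Lemma \ref{l:tree}, and let $\Delta=C_d\tau^{-3}$ be the bound on its depth. Let $L$ be the least power of $2$ that is at least $\max(\Delta^2/\eps,1/\tau)$.

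Fix a smooth $\psi:\R\to[0,1]$, supported in $(0,2/\lambda)$ and equal to $1$ on $[\lambda,1/\lambda]$, with $\|\psi^{(4)}\|_\infty\leq C\lambda^{-4}$. Put $q_\rho=p_\rho/\|p_\rho\|$ and
\[
\Psi=\sum_{\rho:\ p_\rho\text{ is $\tau$-regular}}\one_\rho\,\psi(q_\rho).
\]
Then $\Psi\leq f$. Each $\one_\rho e^{i\xi q_\rho}$ is a product of order $d$, so Fourier inversion gives $\|\Psi\|_{(d)}\leq2^\Delta\|\widehat\psi\|_{L^1}\leq C_{d,\eps}$. It remains to prove that, for each $\tau$-regular leaf, with $q=q_\rho$ and $X=X(H,\sigma)$,
\begin{equation}\label{e:leaf}
E[\one_\rho(X)\psi(q(X))]\geq2^{-|J_\rho|}\big(P[q(U)>0]-C_d\,\eps\big).
\end{equation}
Indeed, the other leaves have total probability at most $\tau\leq\eps$.

Apply (\ref{e:inv}) to a smooth function lying between the indicators of $[-\lambda,\lambda]$ and $[-2\lambda,2\lambda]$, and then use (\ref{e:cw}). This gives $P[|q(U)|\leq\lambda]\leq C_d(\lambda^{1/d}+\tau\lambda^{-4})\leq C_d\,\eps$. Also $P[|q(U)|>1/\lambda]\leq\lambda^2$. Hence
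\begin{equation}\label{e:smooth}
E[\psi(q(U))]\geq P[q(U)>0]-C_d\,\eps .
\end{equation}

The map $H$ is injective on $J_\rho$ except with probability at most $\Delta^2/L\leq\eps$. Fix such an $H$. Then $X\in\rho$ has probability $2^{-|J_\rho|}$. Given this event, the blocks of free coordinates indexed by $H^{-1}(j)\setminus J_\rho$, $j\in[L]$, are independent. Each of them is $4d$-wise independent, since at most one coordinate of its bucket has been fixed.

Replace these blocks by uniform ones, one at a time. At step $j$, write $q=q'+q''$, where $q''$ collects the monomials that meet block $j$, and expand $\psi(q'+q'')$ to third order around $q'$. The Taylor polynomial has degree at most $3d$ in block $j$, so its expectation does not change. All the intermediate vectors are $4d$-wise independent. By (\ref{e:bonami}), the remainder therefore has mean absolute value at most
\[
C\lambda^{-4}E[q''(U)^4]\leq C_d\lambda^{-4}\Big(\sum_{i:\,H(i)=j}\Inf_i(q)\Big)^2 .
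\]
The sum of these bounds over $j$, averaged over all $H$, is at most $C_d\lambda^{-4}(d\tau+d^2/L)\leq C_d\,\eps$. Together with (\ref{e:smooth}), this proves (\ref{e:leaf}).

The last assertion follows by applying the first one to $f$ and to $1-f$.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:C}}

Let $r=\lceil(2d)^{2/\gamma}\rceil\geq2$, $D=d(r-1)$ and $t=2D$, so that $t\leq r^{1+\gamma/2}$. Let $N_0$ be the least power of $2$ that is at least $t$, and put $N_k=N_{k-1}^r$. Let $K\geq0$ be minimal with $N_K\geq n$. Then
\begin{equation}\label{e:K}
N_K\leq\max(N_0,n^r)\qquad\text{and}\qquad r^K\leq r\log n .
\end{equation}
Set $\delta=\eps/((K+1)N_K)$, and take $b\leq C_{d,\gamma}\log(n/\eps)$ from Proposition \ref{p:ext}. For $0\leq k\leq K$, put $\ell_k=\ell+(K-k+1)b$.

We define generators $G_k$ whose output consists of $N_k$ symbols of $\ell_k$ bits. The generator $G_0$ is the identity on $N_0\ell_0$ bits. For $k\geq1$, run $G_{k-1}$ on $t$ independent seeds, regard the outputs as tables, and apply $\Phi$ with the extender $(\{0,1\}^{\ell_k+b})^t\to\{0,1\}^{\ell_k}$ of Proposition \ref{p:ext}.

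Let $\eta_k$ be the error of $G_k$ against products of order $d$. Then $\eta_0=0$, and Proposition \ref{p:step} gives $\eta_k\leq t\eta_{k-1}+N_k\delta$. Since $tN_{k-1}\leq N_k$, induction yields $\eta_k\leq kN_k\delta$. Hence $\eta_K\leq\eps$. We keep the first $\ell$ bits of the first $n$ symbols of $G_K$; by the substitution rule, this does not increase the error.

The seed length is $t^KN_0(\ell+(K+1)b)$. By (\ref{e:K}), $t^K\leq(r\log n)^{1+\gamma/2}$ and $K+1\leq C_{d,\gamma}(\log n)^{\gamma/2}$, which gives the stated bound. Each output symbol requires fewer than $t^K$ evaluations of extenders, so the generator is explicit. \qed

\begin{rem}\label{r:uniform}
Take instead $r=2$, $t=d+1$ and $\phi(v)=\pi(v_1\cdots v_t)$. Step 1 of the proof of Proposition \ref{p:ext} shows that $\phi:\F_{2^b}^t\to\F_2^\mu$ is a $(d,\delta)$-extender when $b\geq\log t+2^t(\mu+\log(1/\delta))$. If $\mu\geq\log(1/\delta)$, one can take $b=2^{t+2}\mu$. The same recursion then multiplies the seed length by $t2^{t+2}$ at each level. It gives seed length $(2\log n)^{Cd}(\ell+\log(n/\eps))$, with an absolute constant $C$.
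\end{rem}

\subsection{Proof of Theorem \ref{t:A} in the Boolean case}

Take $L$ from Proposition \ref{p:hash}, and $\ell=(4d+1)\lceil\log n\rceil$. The generator outputs the vector $X(H,\sigma')$ of (\ref{e:X}). Here $\sigma'$ is independent of $H$ and is produced by Theorem \ref{t:C}, with $L$ symbols of $\ell$ bits and error $\eps n^{-C_d}$, where $C_d$ is the constant of Lemma \ref{l:weights}.

Let $f$ be a PTF of degree $d$. By (\ref{e:norm}), (\ref{e:pull}) and Lemma \ref{l:weights}, replacing $\sigma'$ by a uniform $\sigma$ changes $E[f(X(H,\sigma'))]$ by at most $\eps$. By Proposition \ref{p:hash}, the total error is at most $C_d\,\eps$. By (\ref{e:kwise}) and Theorem \ref{t:C}, the seed length is at most
\[
2\lceil\log(nL)\rceil+C_{d,\gamma}(\log L)^{1+\gamma}\log(nL/\eps).
\]
Since $\log L\leq C_d\log(1/\eps)$, it only remains to divide $\eps$ by a constant depending on $d$. \qed

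\subsection{Proof of Theorem \ref{t:B} in the Boolean case}

Keep $L$ and $\ell$ as above. Let $\delta=\eps/C_{d,\eps}$, where $C_{d,\eps}\geq1$ bounds $\|\Psi\|_{(d)}$ in Proposition \ref{p:hash}. This time take $\sigma'=(R(z_1),\dots,R(z_L))$ from Theorem \ref{t:sample}, with $\Sigma=\{0,1\}^\ell$ and $Q$ the least power of $2$ that is at least $\delta^{-A(L,d)}$. Both $L$ and $Q$ depend only on $d$ and $\eps$. By (\ref{e:kwise}), the number of bits needed for $H$, $R$ and the points $z_j$ is at most
\[
2\lceil\log(nL)\rceil+2d\max(\ell,\log(LQ))+L\log Q\leq Cd^2\log n+C_{d,\eps}.
\]
By (\ref{e:norm}), (\ref{e:pull}) and Proposition \ref{p:hash}, every PTF $f$ of degree $d$ satisfies
\[
E[f(X(H,\sigma'))]\geq E[\Psi(X(H,\sigma'))]\geq E[\Psi(X(H,\sigma))]-\eps\geq E[f(U)]-C_d\,\eps .
\]
Apply this to $1-f$ as well, and rescale $\eps$. \qed

\subsection{The Gaussian case}

For independent signs $x_{ij}$, put $S_i=M^{-1/2}\sum_{j=1}^Mx_{ij}$, $i\in[n]$. When all variables of $p$ but one are fixed, the set $\{p\geq0\}$ is a union of at most $d+1$ intervals. Replace the Gaussian coordinates by the $S_i$, one at a time. By the classical Berry-Esseen theorem,
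\[
\big|P[p(\mathcal N)\geq0]-P[p(S_1,\dots,S_n)\geq0]\big|\leq Cnd/\sqrt M .
\]
This is at most $\eps/2$ for $M=\lceil(2Cnd/\eps)^2\rceil$. Now $p(S_1,\dots,S_n)$ is a polynomial of degree at most $d$ in $nM$ signs, and $\log(nM)\leq3\log n+C_d\log(1/\eps)$. Producing these signs by the Boolean generators, with error $\eps/2$, proves both theorems. \qed

\section{Application: systems of inequalities and congruences}\label{s:appl}

Since products of order $d$ are closed under multiplication, Theorem \ref{t:C} also controls the joint law of several polynomials. In this section, $U$ is uniform on the cube and $d,\gamma$ are fixed.

\begin{cor}\label{c:several}
For every $k\geq1$, there is an explicit generator with seed length
\[
C_{d,\gamma}(\log n)^{1+\gamma}\big(k\log n+\log(1/\eps)\big)
\]
that $\eps$-fools every function $g(f_1,\dots,f_k)$, where $g:\{0,1\}^k\to\{0,1\}$ and $f_1,\dots,f_k$ are PTFs of degree $d$.
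\end{cor}

\begin{proof}
Such a function is a sum of at most $2^k$ terms, each obtained by multiplying $k$ PTFs. By Lemma \ref{l:weights} and submultiplicativity, its norm $\|\cdot\|_{(d)}$ is at most $(2n^{C_d})^k$. Apply (\ref{e:norm}) and Theorem \ref{t:C} with $\ell=1$.
\end{proof}

Enumerating the seeds gives a deterministic algorithm. For fixed $k$, it estimates the proportion of points of the cube satisfying $k$ polynomial inequalities of degree $d$, within any fixed negative power of $n$, from $\exp(O(\log^{2+\gamma}n))$ evaluations. The evaluation points do not depend on the inequalities.

The last statement holds for any modulus, prime or composite.

\begin{cor}
For every $M\geq2$, there is an explicit generator with seed length $C_{d,\gamma}(\log n)^{1+\gamma}\log(nM/\eps)$ whose output $X\in\{0,1\}^n$ has the following property. If $U$ is uniform on $\{0,1\}^n$ and $p$ has integer coefficients and degree at most $d$, then the laws of $p(X)$ and $p(U)$ modulo $M$ are within total variation distance $\eps$.
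\end{cor}

\begin{proof}
The functions $e^{2\pi ijp/M}$ are products of order $d$. Apply Theorem \ref{t:C} with $\ell=1$ and error $\eps/M$. By Fourier inversion on $\mathbb Z/M\mathbb Z$, the two probabilities of each residue differ by at most $\eps/M$.
\end{proof}

\end{document}
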